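\documentclass[12pt]{amsart}
\usepackage{hyperref,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[Betti numbers and fundamental groups]{On the Betti numbers and fundamental groups of manifolds with nonnegative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We show that the sum of the Betti numbers of a complete $n$-manifold with nonnegative sectional curvature is at most $n^{Cn}$ over any field, where $C$ is an absolute constant. This gives Gromov's conjectured bound $2^n$ up to a logarithmic factor in the exponent, whereas the exponent in Abresch's estimate is cubic in $n$. We also show that the fundamental group is generated by at most $12n\log_2n$ elements, which replaces Gromov's exponential bound by one that is sharp up to a logarithmic factor. Both proofs rest on the fact that separated sets at different scales can be multiplied together, so that each dimension of the manifold is counted a bounded number of times.
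\end{abstract}

\maketitle

\section{Introduction} There are few general restrictions on the topology of a manifold with positive or nonnegative sectional curvature. One line of work, which goes back to Synge and was taken up by R. Schoen \cite{S} using minimal two spheres, looks for restrictions which require strict positivity. Some of the expected restrictions of this kind are now known to fail: S. Brendle and P.-K. Hung \cite{BH} have constructed a metric of positive curvature on $S^2\times S^2$, and S. Guo, E. Fang and J. Lu \cite{GFL} have constructed one on $S^3\times S^3$. The main limits on the size of the topology remain two theorems of M. Gromov. The first \cite{G1} bounds the number of generators of the fundamental group of an $n$-manifold with nonnegative curvature, and the second \cite{G2} bounds the sum of its Betti numbers, in both cases by a constant depending only on $n$.

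These constants are very far from the known examples. Gromov conjectured that the sum of the Betti numbers is at most $2^n$, which is its value for the torus. His proof gave a much larger number, and U. Abresch \cite{A} reduced it to one of the form $\exp(Cn^3)$. To our knowledge this has remained the best bound, for positive as well as for nonnegative curvature. In this paper we obtain the conjectured rate of growth up to a logarithm in the exponent.

\begin{theorem}\label{intro-betti} There is an absolute constant $C$ such that every complete connected manifold $M^n$, $n\geq2$, with nonnegative sectional curvature satisfies
\[ \sum_{i=0}^n b_i(M;\mathbb F)\leq n^{Cn}
\]
for every field $\mathbb F$.
\end{theorem}

For the fundamental group, Gromov's argument compares the number of generators with the number of unit vectors in $\mathbb R^n$ whose mutual angles are at least $\pi/3$, and this number is exponential in $n$. The torus needs only $n$ generators. Here too we show that the torus is extremal up to a logarithm.

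\begin{theorem}\label{intro-pi} The fundamental group of a complete connected manifold $M^n$, $n\geq2$, with nonnegative sectional curvature is generated by at most $12n\log_2n$ elements.
\end{theorem}

We do not prove the bound $2^n$ itself, nor a bound of the form $C^n$. The constant in Theorem \ref{intro-betti} is large, so the theorem concerns the behavior in high dimensions.

The two proofs have a common idea. Gromov's proof of the Betti number theorem passes through a sequence of scales, and at each scale it pays a covering number which is at least exponential in the full dimension. For a flat torus whose circles have very different lengths this is wasteful, since only one new direction appears at each scale. We pay only for the new directions. If a separated set at a small scale is orthogonal, in a metric sense, to a separated set at a larger scale, then the geodesics joining them contain a separated copy of the product of the two sets. In this way the product of the covering numbers over all scales is controlled by the number of separated points in a single ball.

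For the fundamental group the orthogonality comes from the deck transformations, and the proof is short. For the Betti numbers it has to be created. We replace balls by superlevel sets of semiconcave functions, which we call cells, and we require each cell to be thin in the directions already counted. The main step is to subdivide a cell into still thinner cells without paying again for those directions. We do this by applying Morse theory to a function which has been made strictly concave by means of an entropy term.

The use of ranks of inclusion maps and of nested coverings is due to Gromov \cite{G2}; see also \cite{A} and J. Cheeger's exposition \cite{C}. Building concave functions from averages of distance functions is an idea of G. Perelman \cite{Pe}, and we use the gradient flow of semiconcave functions as presented by A. Petrunin \cite{Pt}. The coverings come from the ball growing method for decomposing graphs, for which see N. Linial and M. Saks \cite{LS}. Entropy is a familiar regularizing term in convex optimization.

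\section{Separated sets in manifolds with nonnegative curvature}

Throughout the paper $M^n$ is complete and connected and has nonnegative sectional curvature. We write $|xy|$ for the distance and put $\phi_z(y)=\frac12|zy|^2$. A set is {\it $s$-separated} if its distinct points are at distance at least $s$.

A continuous function $f$ on $M$ is {\it $1$-concave} if
\begin{equation}\label{concave} f(\gamma(t))\geq(1-t)f(\gamma(0))+tf(\gamma(1))-\tfrac12t(1-t)\ell^2
\end{equation}
for every geodesic $\gamma:[0,1]\to M$, where $\ell$ is the length of $\gamma$. By Toponogov's theorem each $\phi_z$ is $1$-concave. The condition is preserved by adding a constant, by multiplying by a number in $[0,1]$, and by taking an infimum, provided that the infimum is continuous.

The following inequality is known in the theory of optimal transport (compare \cite[Chapter 8]{V}). It is our tool for multiplying separated sets.

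\begin{lemma}\label{quad} Let $\gamma,\gamma':[0,1]\to M$ be minimizing geodesics from $y$ to $z$ and from $y'$ to $z'$. Then
\[ |\gamma(t)\gamma'(t)|^2\geq(1-t)^2|yy'|^2+t^2|zz'|^2+t(1-t)\Delta,
\]
where $\Delta=|yz'|^2+|y'z|^2-|yz|^2-|y'z'|^2$.
\end{lemma}

\begin{proof} Put $p=\gamma'(t)$. From (\ref{concave}) we have
\begin{align*} |p\gamma(t)|^2&\geq(1-t)|py|^2+t|pz|^2-t(1-t)|yz|^2,\\
|py|^2&\geq(1-t)|yy'|^2+t|yz'|^2-t(1-t)|y'z'|^2,\\
|pz|^2&\geq(1-t)|zy'|^2+t|zz'|^2-t(1-t)|y'z'|^2.
\end{align*}
Substitute the last two inequalities in the first.
\end{proof}

When $y=y'$ we have $\Delta=0$. Thus contracting an $s$-separated set toward a point by the factor $t$, along minimizing geodesics, gives a $ts$-separated set. Letting $t\to0$ and comparing volumes in the tangent space we get the usual packing bound: an $s$-separated set $A$ within distance $R$ of a point has cardinality
\begin{equation}\label{packing} |A|\leq(1+2R/s)^n.
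\end{equation}

Now assume that $M$ is compact and that $f$ is $1$-concave. Its slope is $|\nabla f|(x)=\limsup_{y\to x}\max\{f(y)-f(x),0\}/|xy|$, and (\ref{concave}) implies
\begin{equation}\label{slope} f(y)\leq f(x)+|\nabla f|(x)\,|xy|+\tfrac12|xy|^2.
\end{equation}
We will use the following standard facts \cite[Sections 1 and 2]{Pt}. The function $f$ has a gradient flow $\Theta_t:M\to M$, $t\geq0$, which is a continuous semigroup of $e^t$-Lipschitz maps. At every time the right-hand speed of a trajectory is $|\nabla f|$, and
\[ f(\Theta_tx)-f(x)=\int_0^t|\nabla f|^2(\Theta_sx)\,ds.
\]
The Lipschitz bound, applied to nearby points of one trajectory, gives $|\nabla f|(\Theta_1x)\leq e|\nabla f|(\Theta_sx)$ for $0\leq s\leq1$. Therefore
\begin{equation}\label{flow} |\nabla f|^2(\Theta_1x)\leq e^2\big(f(\Theta_1x)-f(x)\big).
\end{equation}

\section{Coverings and ranks in homology}

We fix the field $\mathbb F$ and write $H$ for the direct sum of the singular homology groups with coefficients in $\mathbb F$. For an inclusion of spaces or of pairs, $\rk(X\to Y)$ denotes the rank, possibly infinite, of $H(X)\to H(Y)$. In this section we prove two ways of estimating a rank by a sum, and we construct the coverings which will be used.

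\begin{lemma}\label{levels} Let $G$ be a bounded continuous function on $M$ and put $X_c=\{G>c\}$. For any $b$ and any $a>0$,
\[ \rk(X_b\to X_{b-a})\leq\sum_{c=b,\,b+a,\,b+2a,\dots}\rk\big(X_c\to(X_{c-a},X_{c+a})\big).
\]
\end{lemma}

\begin{proof} Let $W_c$ be the image of $H(X_c)$ in $H(X_{b-a})$. A class in $H(X_c)$ which vanishes in $H(X_{c-a},X_{c+a})$ has its image in $W_{c+a}$. Hence the term indexed by $c$ is at least $\dim W_c/W_{c+a}$. Since $W_c=0$ for large $c$, these dimensions add up to $\dim W_b$.
\end{proof}

The next lemma is a variant of Gromov's covering lemma. What matters for us is that the sum runs over the nerve of the smallest covering. The larger sets are allowed to overlap in an arbitrary way.

\begin{lemma}\label{nerve} Let $X'\subset X$ be open subsets of $M$, let $Q'\subset Q$ be finite sets, and suppose that for $\nu\in Q$ we have open sets
\[ V_\nu\subset C_\nu^0\subset C_\nu^1\subset\dots\subset C_\nu^{n+1}\subset X,
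\]
with $C_\nu^{n+1}\subset X'$ for $\nu\in Q'$. Put $U=\bigcup_{\nu\in Q}V_\nu$, $U'=\bigcup_{\nu\in Q'}V_\nu$, and $C_\sigma^j=\bigcap_{\nu\in\sigma}C_\nu^j$. Then
\[ \rk\big((U,U')\to(X,X')\big)\leq\sum_\sigma\rk\big(C_\sigma^{n-\dim\sigma}\to C_\sigma^{n-\dim\sigma+1}\big),
\]
where $\sigma$ runs over the simplices of dimension at most $n$ in the nerve of $\{V_\nu\}$.
\end{lemma}

\begin{proof} Let $\mathcal N$ be this nerve, and let $\mathcal N'$ consist of the simplices with all vertices in $Q'$. Form the double complex $\bigoplus_{\sigma\in\mathcal N}S_*(C_\sigma^j)$ of singular chains, whose second differential is the alternating sum of the inclusions corresponding to the faces of $\sigma$. Let $T^j$ be the total complex of its quotient by the part indexed by $\mathcal N'$. By the Mayer-Vietoris principle the same construction with the sets $V_\nu$ computes $H(U,U')$. The augmentation maps $T^{n+1}$ to $S_*(X,X')$, so the map in the lemma factors through $H(T^0)\to H(T^{n+1})$.

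Let $T_d^j\subset T^j$ be the subcomplex with $\dim\sigma\leq d$, and let $\rho_d$ be the rank of $H(T_d^{n-d})\to H(T_d^{n+1})$, with $\rho_{-1}=0$. The homology of $(X,X')$ vanishes above degree $n$, and $T_n^0$ contains all chains of $T^0$ of degree at most $n$. Thus the rank which we want to estimate is at most $\rho_n$.

Consider the map $H(T_d^{n-d})\to H(T_d^{n-d+1}/T_{d-1}^{n-d+1})$. Its rank is at most the sum of $\rk(C_\sigma^{n-d}\to C_\sigma^{n-d+1})$ over the $d$-simplices. If a class lies in its kernel, then the image of that class in $H(T_d^{n-d+1})$ comes from $H(T_{d-1}^{n-d+1})$. So the image of the kernel in $H(T_d^{n+1})$ has dimension at most $\rho_{d-1}$. Induction on $d$ gives the result.
\end{proof}

\begin{lemma}\label{cover} Let $\Omega\subset M$ be bounded and nonempty, and let $N$ be the largest cardinality of a $2w$-separated subset of $\Omega$. Then $\Omega$ has a finite covering by open subsets of $M$, of diameter at most $16w\log_2N+4w$, whose nerve has at most $2N^2$ simplices.
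\end{lemma}

\begin{proof} Let $Y\subset\Omega$ be $2w$-separated with $|Y|=N$. The open balls of radius $2w$ about the points of $Y$ cover $\Omega$. We divide $Y$ into colored clusters. Choose $y\in Y$, let $p_l$ be the number of points of $Y$ at distance at most $8wl$ from $y$, and take the first integer $l\geq0$ with $p_{l+1}\leq2p_l$. Then $l\leq\log_2N$. Make these $p_l$ points a cluster, set aside the next $p_{l+1}-p_l$ points, and repeat the procedure within the set of remaining points until none remain. The clusters so obtained receive the first color. They contain at least half of $Y$ and are more than $8w$ apart. Now start again with the points which were set aside and a new color. At most $1+\log_2N$ colors are needed.

To each cluster associate the union of the open $2w$-balls about its points. These sets cover $\Omega$ and have the stated diameter. If several of them meet, then there is $y\in Y$ whose distance to each of the corresponding clusters is less than $4w$. For a given $y$ at most one cluster of each color is this close. The number of simplices is therefore at most $N\cdot2^{1+\log_2N}$.
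\end{proof}

\section{Subdividing thin cells}

In this section $M$ is compact. We put
\[ k=64,\qquad L=\max\{n,L_0\},
\]
where $L_0$ is a sufficiently large absolute constant. We will absorb absolute constants into powers of $L$ without further comment. To a scale $r>0$ we associate the numbers
\[ m=L^{-2}r^2,\quad \delta=L^{-26}r,\quad w=L^{-30}r,\quad D_i=L^{3i+5}m.
\]
The next scale is $r'=L^{-4}r$, and the corresponding value of $m$ is $m'=L^{-8}m$. For a nonempty finite set $A$ we write $\lambda(A)=\log_2(2|A|)\geq1$.

\begin{lemma}\label{size} If $A$ is $s$-separated and lies within distance $5L^{30}s\lambda(A)$ of a point, then $\lambda(A)\leq L^2$ and $|A|\leq L^{33n}$.
\end{lemma}

\begin{proof} By (\ref{packing}) we have $\lambda\leq1+n\log_2(11L^{30}\lambda)$. If $\lambda>L^2$, the right side is at most $1+\sqrt\lambda\log_2(11\lambda^{16})$, which is less than $\lambda$. Hence $\lambda\leq L^2$, and a second use of (\ref{packing}) bounds $|A|$.
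\end{proof}

\begin{definition}\label{cell} A {\it cell} of scale $r$ is a tuple $(F,\Omega,A_1,\dots,A_k)$ with the following properties for $1\leq i\leq k$.
\begin{enumerate}
\item[(i)] $F$ is a $1$-concave function on $M$, and $\Omega$ is a nonempty connected set of diameter at most $r$ which contains $\{F>-m\}$.
\item[(ii)] $A_i\subset M$ is nonempty, finite and $L^{4i}w$-separated, and
\[ |yz|\leq L^{4i}r\big(1+4\lambda(A_i)\big)\quad\text{for all }y\in\Omega,\ z\in A_i.
\]
\item[(iii)] There are numbers $\psi_{i,z}$ such that each $y\in\Omega$ satisfies $\phi_z(y)\geq\psi_{i,z}$ for all $z\in A_i$, and satisfies $\phi_z(y)\leq\psi_{i,z}+D_i$ for all but at most $\frac i{2k}|A_i|$ of the points $z\in A_i$.
\end{enumerate}
The {\it rank} of the cell is $\rk(\{F>0\}\to\{F>-m\})$.
\end{definition}

The set $A_i$ records the directions which were visible $i$ scales earlier, and condition (iii) says that $\Omega$ is thin in these directions.

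We attach two more numbers to a cell. The first, $N$, is the largest cardinality of a $2w$-separated subset of $\Omega$. To define the second, call a nonempty finite set $A\subset M$ {\it admissible} if for some $s\geq w$ it is $s$-separated and
\[ |yz|\leq4L^{30}s\lambda(A)\quad\text{for all }y\in\Omega,\ z\in A.
\]
A single point of $\Omega$ is admissible. We let $E$ be the largest cardinality of an admissible set. By Lemma \ref{size},
\begin{equation}\label{Ebound} 1\leq E\leq L^{33n}.
\end{equation}

\begin{lemma}\label{A0} For any cell there is a set $A_0$ with $|A_0|=E$ which satisfies {\rm(ii)} and {\rm(iii)} with $i=0$.
\end{lemma}

\begin{proof} Contract a largest admissible set toward a point of $\Omega$ by the factor $w/s$. The resulting set $A_0$ satisfies (ii). By Lemma \ref{size} we have $|yz|\leq5L^2r$ for $y\in\Omega$ and $z\in A_0$. So the oscillation of $\phi_z$ on $\Omega$ is at most $5L^2r^2\leq D_0$, and we take $\psi_{0,z}=\inf_\Omega\phi_z$.
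\end{proof}

The next lemma shows that the separated points of a cell represent new directions.

\begin{lemma}\label{product} If $N\geq4$, then $E\geq\frac12N|A_k|$.
\end{lemma}

\begin{proof} Let $Y\subset\Omega$ be $2w$-separated with $|Y|=N$. Call a pair $(y,z)\in Y\times A_k$ good if $\phi_z(y)\leq\psi_{k,z}+D_k$. By (iii) at least half of the pairs are good. For each good pair choose a minimizing geodesic $\gamma:[0,1]\to M$ from $y$ to $z$, and take the point $\gamma(t)$ with $t=L^{-4k}$.

We apply Lemma \ref{quad} to two distinct good pairs $(y,z)$ and $(y',z')$. If $y=y'$, the two points are at distance at least $t|zz'|\geq w$. If $y\neq y'$, we use (iii) to get
\[ \Delta=2\big(\phi_{z'}(y)-\phi_{z'}(y')\big)+2\big(\phi_z(y')-\phi_z(y)\big)\geq-4D_k.
\]
Since $tD_k=L^{-59}m=L^{-1}w^2$, the squared distance is at least $4(1-t)^2w^2-4L^{-1}w^2\geq w^2$.

The chosen points thus form a $w$-separated set $A$ with $|A|\geq\frac12N|A_k|\geq2|A_k|$. Their distance to any point of $\Omega$ is at most $r+r(1+4\lambda(A_k))\leq4r\lambda(A)$. Hence $A$ is admissible with $s=w$.
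\end{proof}

We now come to the main step. It subdivides a cell at a cost which depends only on $N$.

\begin{proposition}\label{subdivide} Let $(F,\Omega,A_1,\dots,A_k)$ be a cell of scale $r$, and let $A_0$ be given by Lemma \ref{A0}. There are finitely many cells of scale $r'$ of the form $(F',\Omega',A_0,\dots,A_{k-1})$, with $\Omega'\subset\Omega$, the sum of whose ranks is at least the rank of the given cell. Their number is at most $1$ if $N<L$, and at most $(N/2)^9$ if $N\geq L$.
\end{proposition}

\begin{proof} We may assume that $\{F>0\}$ is nonempty. Put
\[ K=\{F>-m\},\qquad a=(r')^2=L^2m'=L^{-6}m,\qquad b=2m/3.
\]

\smallskip
{\it Step 1. A function which replaces $F$.} Consider the $1$-concave functions
\[ v_*=\min\{F+m,m\},\qquad v_{i,z}=\frac m{D_i}\min\{\phi_z-\psi_{i,z},D_i\},
\]
where $0\leq i<k$ and $z\in A_i$. We regard them as the components $v_\alpha$ of a vector valued function $v$. They are at most $m$ on $M$, and they are nonnegative on $K$. We write $\langle u\rangle$ for the mean of the components of a vector $u$, with weight $3/4$ for the index $*$ and weight $1/(4k|A_i|)$ for the index $(i,z)$. Then $\langle v\rangle\geq3m/4$ on $\{F>0\}$, and $\langle v\rangle\leq m/4$ outside $K$.

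There is a finite set $P\subset K$ with $\log|P|\leq L^2$ such that each $y\in K$ satisfies $\max_\alpha|v_\alpha(y)-v_\alpha(p)|\leq a/2$ for some $p\in P$. Indeed, by (ii) and Lemma \ref{size} the functions $v_{i,z}$ are $L^{4k}r$-Lipschitz on $K$. We cover $K$ by the balls of radius $\rho=a/(4L^{4k}r)$ about a maximal $\rho$-separated subset, divide each ball according to the value of $v_*$ using intervals of length $a/2$, and choose a point of $K$ in each part which meets $K$. By (\ref{packing}) this uses at most $L^{300n}$ points.

For a probability vector $\xi=(\xi_p)_{p\in P}$ we put $\bar v(\xi)=\sum\xi_pv(p)$ and $\Ent(\xi)=-\sum\xi_p\log\xi_p$, so that $0\leq\Ent\leq L^2$. The second derivative of $\Ent$ in the direction $\zeta$ is $-\sum\zeta_p^2/\xi_p\leq-\|\zeta\|_1^2$. Thus $\Ent$ is concave, and
\begin{equation}\label{entropy} \Ent\Big(\frac{\xi+\xi'}2\Big)\geq\frac{\Ent(\xi)+\Ent(\xi')}2+\frac18\|\xi-\xi'\|_1^2.
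\end{equation}
For $y\in M$ we define
\[ g(y,\xi)=\min_\alpha\big(v_\alpha(y)-\bar v_\alpha(\xi)\big)+\langle\bar v(\xi)\rangle+L^{-3}m'\Ent(\xi)
\]
and $G(y)=\max_\xi g(y,\xi)$, and we choose a maximizing vector $\xi_y$. The function $G$ is continuous. It is $1$-concave, since $g$ satisfies (\ref{concave}) when $y$ moves along a geodesic and $\xi$ moves linearly between the maximizing vectors of its endpoints.

A minimum is at most a mean, so $G\leq\langle v\rangle+a$ on $M$. By concentrating $\xi$ at a suitable point of $P$ we see that
\begin{equation}\label{Glower} G\geq\langle v\rangle-a\quad\text{on }K.
\end{equation}
With the notation $X_c=\{G>c\}$ it follows that $G\leq m+a$ and
\begin{equation}\label{sandwich} \{F>0\}\subset X_b\subset X_{b-a}\subset K.
\end{equation}

\smallskip
{\it Step 2. The new cells.} We call $q$ a {\it center} if $G(q)>b$ and $|\nabla G|(q)\leq4r'$. For a center $q$ we define the $1$-concave function
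\[ F_q(y)=\min\Big\{g(y,\xi_q)-G(q),\ \inf_{z\in\Omega}\big(\phi_z(y)-\phi_z(q)\big)\Big\}
\]
and the open sets $C_q^j=\{F_q>-(j+1)m'\}$ for $0\leq j\leq n+1$. We have $F_q(q)=0$ and $G\geq G(q)+F_q$. Since $(n+2)m'\leq a/8$, this gives
\begin{equation}\label{inside} C_q^{n+1}\subset\{G>G(q)-a/8\}\subset K.
\end{equation}
For $y\in C_q^{n+1}$ we may therefore take $z=y$ in the definition of $F_q$, and we find that $|qy|<r'/2$.

Let $\Omega_q$ be the union of the minimizing geodesics from $q$ to the points of $C_q^{n+1}$. It is connected and has diameter at most $r'$. By (\ref{concave}) we have $F_q>-a$ on $\Omega_q$, and so $\Omega_q\subset K\subset\Omega$.

We claim that $\Omega_q$ and the shifted list $A_0,\dots,A_{k-1}$ satisfy (ii) and (iii) at scale $r'$. Condition (ii) is inherited from $\Omega$. To prove (iii), put
\[ \beta_\alpha=\bar v_\alpha(\xi_q)+\min_{\alpha'}\big(v_{\alpha'}(q)-\bar v_{\alpha'}(\xi_q)\big).
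\]
Then $g(y,\xi_q)-G(q)=\min_\alpha(v_\alpha(y)-\beta_\alpha)$ and $\langle\beta\rangle\geq G(q)-a$. Let $y\in\Omega_q$. Since $F_q(y)>-a$, all the numbers $u_\alpha=v_\alpha(y)-\beta_\alpha+a$ are positive. Since $q$ is a center, (\ref{slope}) gives $G(y)\leq G(q)+3a$. Together with (\ref{Glower}) this yields $\langle u\rangle\leq6a$. For each $i$ the average of $u_{i,z}$ over $A_i$ is thus at most $24ka$. It follows that $u_{i,z}\leq La=L^3m'$ for all but at most $\frac1{2k}|A_i|$ of the points $z$. The numbers
\[ \psi'_{i+1,z}=\psi_{i,z}+\frac{D_i}m(\beta_{i,z}-a)
\]
do not depend on $y$, and we have
\[ \phi_z(y)-\psi'_{i+1,z}\geq\frac{D_i}m\,u_{i,z}\geq0.
\]
The first inequality is an equality whenever $\phi_z(y)\leq\psi_{i,z}+D_i$. Hence $\phi_z(y)\leq\psi'_{i+1,z}+L^{3(i+1)+5}m'$ for all but at most $\frac{i+1}{2k}|A_i|$ of the points $z$, which proves the claim.

Now let $\sigma$ be a nonempty finite set of centers, let $q\in\sigma$, and let $0\leq j\leq n$. Taking $F'=\min_{p\in\sigma}F_p+(j+1)m'$ and $\Omega'=\Omega_q$, we obtain a cell of the required form whose rank is
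\begin{equation}\label{child} \rk\Big(\bigcap_{p\in\sigma}C_p^j\to\bigcap_{p\in\sigma}C_p^{j+1}\Big).
\end{equation}

\smallskip
{\it Step 3. Nearby points lie in a common cell.} We show that if $q$ is a center and $y\in\Omega$, then
\begin{equation}\label{capture} |qy|\leq\delta\ \text{ and }\ G(y)\geq G(q)-5r'\delta\quad\Longrightarrow\quad y\in C_q^0.
\end{equation}
This is where the entropy term is needed, since the functions $v_\alpha$ may vary by much more than $m'$ over a distance $\delta$. Let $x$ be the midpoint of a minimizing geodesic from $q$ to $y$. By (\ref{slope}),
\[ G(x)\leq G(q)+2r'\delta+\tfrac18\delta^2.
\]
On the other hand, evaluating $g$ at $(x,(\xi_q+\xi_y)/2)$ and using (\ref{concave}) and (\ref{entropy}), we get
\[ G(x)\geq\tfrac12\big(G(q)+G(y)\big)-\tfrac18\delta^2+\tfrac18L^{-3}m'\|\xi_q-\xi_y\|_1^2.
\]
Since $r'\delta=L^{-20}m'$, these inequalities give $\|\xi_q-\xi_y\|_1^2\leq40L^{-17}$. The components of $\bar v(\xi_q)$ and $\bar v(\xi_y)$ therefore differ by at most $m\|\xi_q-\xi_y\|_1\leq7L^{-1/2}m'$. Consequently
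\[ g(y,\xi_q)\geq G(y)-14L^{-1/2}m'-L^{-1}m'>G(q)-m'.
\]
We also have $\phi_z(y)-\phi_z(q)\geq-r\delta=-L^{-16}m'$ for $z\in\Omega$. This proves (\ref{capture}).

\smallskip
{\it Step 4. The case $N<L$.} The connected set $\Omega$ is covered by $N$ open balls of radius $2w$, so in this case
\begin{equation}\label{small} \diam\Omega\leq4Lw\leq\delta.
\end{equation}
Let $q$ be a maximum point of $G$. It is a center. If $y\in X_b$ and $G(y)\leq G(q)-\delta^2$, then (\ref{slope}) and (\ref{small}) give $|\nabla G|(y)\geq\delta/2$. Hence in a uniform finite time the gradient flow deforms $X_b$, within itself, into $X_b\cap\{G>G(q)-\delta^2\}$. By (\ref{capture}) this set lies in $C_q^0$. In view of (\ref{sandwich}) and (\ref{inside}), the rank of the given cell is at most $\rk(C_q^0\to C_q^1)$, which is the rank of a single new cell.

\smallskip
{\it Step 5. The case $N\geq L$.} By (\ref{sandwich}) and Lemma \ref{levels}, the rank of the given cell is bounded by a sum of at most $m/a=L^6$ terms of the form
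\begin{equation}\label{slab} \rk\big(X_c\to(X_{c-a},X_{c+a})\big),\qquad c\geq b.
\end{equation}
Fix $c$, and let $S$ be the set of centers $q$ with $c<G(q)\leq c+2a$. Since $2e^2<16$, the estimate (\ref{flow}) shows that the gradient flow of $G$ satisfies $\Theta_1(X_c)\subset S\cup X_{c+2a}$.

By (\ref{packing}) we have $\log_2N\leq L^2$, so the covering of $\Omega$ given by Lemma \ref{cover} consists of sets of diameter at most $\delta$. Let $\{W_\nu\}_{\nu\in Q}$ be those of its members which meet $S$, and choose $q_\nu\in W_\nu\cap S$. If $y\in W_\nu\cap S$, then (\ref{slope}), applied at both $y$ and $q_\nu$, gives $|G(y)-G(q_\nu)|\leq5r'\delta$. By (\ref{capture}) the open sets
\[ V_\nu=W_\nu\cap C_{q_\nu}^0\cap\{G<G(q_\nu)+a/2\}
\]
therefore cover $S$. Their nerve has at most $2N^2$ simplices.

Let $Q'=\{\nu:G(q_\nu)>c+3a/2\}$, and define $U$ and $U'$ as in Lemma \ref{nerve}. Then $U\cap X_{c+2a}\subset U'$. By (\ref{inside}) the set $C_{q_\nu}^{n+1}$ lies in $X_{c-a}$ for all $\nu$, and it lies in $X_{c+a}$ for $\nu\in Q'$. The map $\Theta_1$ is homotopic to the identity within $X_c$. Using excision we can thus factor the map in (\ref{slab}) as
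\begin{align*} H(X_c)&\to H(U\cup X_{c+2a},X_{c+2a})\cong H(U,U\cap X_{c+2a})\\
&\to H(U,U')\to H(X_{c-a},X_{c+a}).
\end{align*}
Lemma \ref{nerve} bounds the rank of the last arrow by a sum of at most $2N^2$ numbers of the form (\ref{child}). Altogether we use at most $2L^6N^2\leq2N^8\leq(N/2)^9$ new cells. This proves Proposition \ref{subdivide}.
\end{proof}

\section{Betti numbers and generators for manifolds of nonnegative curvature}

We can now prove the two theorems of the introduction. We begin with Theorem \ref{intro-betti}, which follows from the next statement because $\max\{n,L_0\}\leq n^{\log_2L_0}$ for $n\geq2$.

\begin{theorem}\label{betti} If $M^n$ is complete and connected with nonnegative sectional curvature, then for every field $\mathbb F$,
\[ \sum_i b_i(M;\mathbb F)\leq\big(\max\{n,L_0\}\big)^{20000\,n}.
\]
\end{theorem}

\begin{proof} By the soul theorem \cite{CG}, $M$ is homotopy equivalent to a compact totally geodesic submanifold. We may therefore assume that $M$ is compact and of positive dimension. Take $r=L\diam M$, $F\equiv1$ and $\Omega=M$, and let each $A_i$ be a single point. With $\psi_{i,z}=0$ this is a cell, and its rank is the sum of the Betti numbers of $M$.

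We apply Proposition \ref{subdivide} to this cell, then to each of the resulting cells, and so on. This produces a rooted tree of cells. In every generation the sum of the ranks is at least the sum of the Betti numbers.

Consider a path from the root, and let $N_j$ and $E_j$ be the numbers attached to its cell in generation $j$. Put $E_j=1$ for $j<0$. A set which is admissible for a cell is admissible for its children, so $E_j$ is nondecreasing. The set $A_k$ in generation $j$ has $E_{j-k}$ elements. Hence Lemma \ref{product} gives $N_j/2\leq E_j/E_{j-k}$ whenever $N_j\geq L$. By (\ref{Ebound}), for a path which reaches generation $J$ we have
\begin{equation}\label{telescope} \prod_{\substack{0\leq j\leq J\\ N_j\geq L}}\frac{N_j}2\leq\prod_{j=0}^J\frac{E_j}{E_{j-k}}=\prod_{j=J-k+1}^JE_j\leq L^{33kn}.
\end{equation}
It follows that along any path the product of the numbers of children is at most $L^{297kn}\leq L^{20000n}$. Place a unit mass at the root and divide the mass of each cell equally among its children. Every cell then has mass at least $L^{-20000n}$, so each generation contains at most $L^{20000n}$ cells.

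It remains to find a generation in which all ranks are at most one. By (\ref{telescope}) the number of cells with $N\geq L$ on a path is uniformly bounded. These cells have finitely many children, and all other cells have at most one. The whole tree therefore contains only finitely many cells with $N\geq L$. In a sufficiently late generation every cell satisfies (\ref{small}), with $\delta$ less than the injectivity radius of $M$. If the set $\{F>0\}$ of such a cell is nonempty, we can contract it to one of its points along minimizing geodesics. By (\ref{concave}) the contraction takes place in $\{F>-\delta^2/8\}\subset\{F>-m\}$. So the rank of the cell is at most one, and Theorem \ref{betti} is proved.
\end{proof}

\begin{remark} Applying the theorem to the universal cover, over all prime fields, we see that $\pi_2(M)$ is generated as an abelian group by at most $n^{Cn}$ elements. Likewise each $H_i(M;\mathbb Z)$ is generated by at most $n^{Cn}$ elements. The lens spaces show that the order of the torsion cannot be bounded.
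\end{remark}

We turn to Theorem \ref{intro-pi}. We use the short generators introduced by Gromov \cite{G1}. Instead of counting their directions, we use Lemma \ref{quad} to construct $2^d$ separated points from $d$ generators.

\begin{theorem}\label{generators} If $M^n$, $n\geq2$, is complete and connected with nonnegative sectional curvature, then $\pi_1(M)$ is generated by at most $12n\log_2n$ elements.
\end{theorem}

\begin{proof} Let $\Gamma=\pi_1(M)$ act on the universal cover $\tilde M$, and fix $x\in\tilde M$. Let $\Gamma_0$ be the trivial subgroup. As long as $\Gamma_{i-1}\neq\Gamma$, choose $g_i\notin\Gamma_{i-1}$ for which $\ell_i=|x\,g_ix|$ is as small as possible, and put $\Gamma_i=\langle g_1,\dots,g_i\rangle$. Suppose that this process continues for at least $d\geq2$ steps. Then $0<\ell_1\leq\dots\leq\ell_d$.

Put $s_i=\frac1d(1-\frac1d)^{d-i}$. For $i=d,d-1,\dots,1$ we construct a set $B_i$ of $2^{d-i+1}$ points, within distance $(d-i+1)\ell_i$ of $x$, such that
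\begin{equation}\label{orbits} |p\,hp'|\geq s_i\ell_i\quad\text{for all }h\in\Gamma_{i-1}\text{ and all distinct }p,p'\in B_i.
\end{equation}
We may take $B_d=\{x,g_dx\}$.

Suppose that $B_{i+1}$ has been constructed. We replace each $z\in B_{i+1}$ by a point of its $\Gamma_i$-orbit which is closest to $x$, and this preserves the required properties. Put $t=(1-\frac1d)\ell_i/\ell_{i+1}$, and let $z_t$ be the point with parameter $t$ on a minimizing geodesic from $x$ to $z$. We define
\[ B_i=\{uz_t:\ u\in\{1,g_i\},\ z\in B_{i+1}\}.
\]
These points lie within distance $\ell_i+t(d-i)\ell_{i+1}\leq(d-i+1)\ell_i$ of $x$.

Take $(u,z)\neq(u',z')$ and $h\in\Gamma_{i-1}$. We apply Lemma \ref{quad} to the translated geodesics from $ux$ to $uz$ and from $hu'x$ to $hu'z'$. Since $z$ and $z'$ are closest to $x$ in their $\Gamma_i$-orbits, we have $\Delta\geq0$. Therefore
\[ |uz_t\ hu'z'_t|^2\geq(1-t)^2|ux\ hu'x|^2+t^2|uz\ hu'z'|^2.
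\]
If $u\neq u'$, then $u^{-1}hu'\notin\Gamma_{i-1}$, and the first term is at least $(\ell_i/d)^2\geq(s_i\ell_i)^2$. If $z\neq z'$, then the second term is at least $(ts_{i+1}\ell_{i+1})^2=(s_i\ell_i)^2$. This proves (\ref{orbits}), and it shows that $|B_i|=2|B_{i+1}|$.

Since $s_1\geq1/(ed)$, the packing bound (\ref{packing}) applied to $B_1$ gives
\begin{equation}\label{final} 2^d\leq(1+2ed^2)^n\leq(7d^2)^n.
\end{equation}
The function $d-n\log_2(7d^2)$ is increasing for real $d\geq3n$. It is positive at $d=12n\theta$, where $\theta=\log_2n\geq1$, because there
\[ \log_2(7d^2)<10+2\theta+2\log_2\theta\leq12\theta.
\]
So (\ref{final}) forces $d<12n\log_2n$. The process must stop within this many steps, and this proves Theorem \ref{generators}.
\end{proof}

\begin{remark} For large $n$ the inequality (\ref{final}) gives $(2+o(1))n\log_2n$ generators. In both theorems the logarithm enters through the packing bound, which we apply with a ratio $R/s$ that is polynomial in $n$. We do not know whether it can be removed from either of them.
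\end{remark}

\end{document}
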